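\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsthm,geometry}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{parn}{}[subsection]
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[\'Etale and analytic cylinders]{Affine varieties of negative Kodaira dimension:\\ existence of \'etale and analytic cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Miyanishi--Sugie characterization of affine ruled surfaces is known to fail in higher dimension for the Zariski topology. We prove that it holds in every dimension for the \'etale and the Euclidean topologies. A smooth complex affine variety has negative logarithmic Kodaira dimension if and only if it receives an \'etale morphism from a cylinder $Z\times\A^1$, if and only if it contains an open analytic subset which is the product of a ball with $\A^1$, with algebraic lines as fibers. Both cylinders come from a smooth rational curve with trivial normal bundle which meets the boundary of a suitable completion once.
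\end{abstract}
\maketitle

\section*{Introduction}

Much of the theory of affine surfaces rests on the theorem of Miyanishi and Sugie \cite{MS80}: a smooth complex affine surface of negative logarithmic Kodaira dimension contains a \emph{cylinder}, that is, a Zariski open subset $Z\times\A^1$. Dubouloz and Kishimoto \cite{DK16} showed that in a family of such surfaces the cylinders can be chosen simultaneously, after a finite \'etale extension of a dense open subset of the base. They also showed \cite{DK15} that the theorem itself is false in every dimension $n\geq3$.

The usual substitute is $\A^1$-uniruledness, which only asks for a nonconstant morphism $\A^1\to X$ through a general point. It was established for open surfaces of negative Kodaira dimension by Keel and McKernan \cite{KM99}, whose log bend-and-break conjecture has recently been proved in all dimensions by Chen and Tseng \cite{CT26}. This substitute forgets the product structure. The curves may be singular and may meet their neighbours, and these defects cannot be removed by blowing up without changing $X$. Miyanishi had proposed, for smooth loci of log del Pezzo surfaces, to recover a cylinder on a finite \'etale cover, but this was disproved in \cite[\S 21.4]{KM99}.

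Our main result is that on a smooth affine variety the product structure always exists once the Zariski topology is refined.

\begin{thm*}
For a smooth connected complex affine variety $X$ of dimension $n\geq1$, the following are equivalent:

a) The logarithmic Kodaira dimension $\kappa(X)$ is negative.

b) There is a smooth projective completion $\overline X$ of $X$ with SNC boundary $D$, and a smooth rational curve $C\subset\overline X$, not contained in $D$, such that $N_{C/\overline X}\simeq\cO_C^{\oplus(n-1)}$ and $D\cdot C=1$.

c) There is a smooth affine variety $Z$ and an \'etale morphism $\pi:Z\times\A^1\to X$ such that every point of $Z$ has a Euclidean neighbourhood $U$ for which $\pi|_{U\times\A^1}$ is injective.

d) There is a ball $U\subset\C^{n-1}$ and an open holomorphic embedding $U\times\C\hookrightarrow X$ which maps every $\{z\}\times\C$ onto a closed algebraic curve.
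\end{thm*}

In particular, a general point of such a variety lies on a smooth closed affine line. When $n=2$ the curve in b) is a divisor of self-intersection zero, so its deformations are pairwise disjoint and form a Zariski cylinder. In higher dimension only nearby deformations need be disjoint. This accounts for the counterexamples of \cite{DK15}. We do not know whether the degree of $\pi$ can be bounded in terms of $n$.

The main difficulty is to remove the singularities of the curves. General position does this only for curves whose deformations through a point sweep out at least three dimensions. For projective varieties such curves are made by attaching rational curves to each other and smoothing the union, following Campana and Koll\'ar--Miyaoka--Mori (see \cite{Ko96}). But two affine lines attached in $X$ smooth to a curve with two places at infinity. Chen and Zhu \cite{CZ19} developed the deformation theory of $\A^1$-curves and glue them along the boundary; see \cite{CT26b,Xu26} for recent results on free curves in open varieties and orbifolds. We proceed differently: we move the germ at infinity of one curve along the curves of a second family, and reglue it to the affine part. The second family is thus used as a spray in the sense of Gromov \cite{Gr89}, as families of rational curves are in Oka theory \cite{ADGWX}. This yields a fibration of an affine open subset of $X$ with $\A^1$-connected fibers, which is maximal with this property (Theorem \ref{thm:quotient}). If its fibers have dimension at least three, general position applies. Otherwise \cite{MS80} and \cite{DK16} apply. Finally, blow-ups at infinity make the normal bundle trivial. Lowering a normal bundle by blow-ups is a classical device, used for instance in \cite{IN03}.

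Section 1 collects the facts we need on affine lines. Section 2 contains the regluing argument and the construction of the fibration. In Section 3 we prove the theorem, deduce a version for families of any relative dimension, and discuss its sharpness.

\section{Affine lines on affine varieties}

Throughout, $X$ is a smooth connected closed subvariety of $\A^N_\C$ of dimension $n\geq1$, with function field $K$. An \emph{$\A^1$-curve} is a nonconstant morphism $\gamma:\A^1=\operatorname{Spec}\C[\tau]\to X$; it is automatically finite. We write $H_d$ for the affine scheme of morphisms $\A^1\to X$ whose coordinates have degree at most $d$.

\subsection{Covering families and free curves}

\begin{parn}
A \emph{covering family} is an irreducible variety $M$ with a dominant morphism $e:M\times\A^1\to X$ which is nonconstant on a general fiber of $M\times\A^1\to M$. Consider the two-point evaluation
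\[
e_2:M\times\A^2\to X\times X,\qquad(\gamma,\tau_1,\tau_2)\mapsto(\gamma(\tau_1),\gamma(\tau_2)),
\]
and put $r(M)=\dim\operatorname{Im}(e_2)-n\geq1$. When covering families exist, we let $r(X)$ be the maximum of the integers $r(M)$.
\end{parn}

\begin{parn}\label{par:def}
We use logarithmic deformation theory in the following form, valid in any characteristic \cite[\S5]{KM99}. Let $D$ be an SNC divisor on a smooth quasi-projective variety $V$, let $f:C\to V$ be a morphism from a smooth projective curve with $f(C)\not\subset D$, and let $\Sigma\subset C\setminus f^{-1}(D)$ be finite. Consider the scheme of morphisms which agree with $f$ on $\Sigma$ and pull back each component of $D$ to the same divisor as $f$ does. Its tangent and obstruction spaces at $f$ are the $H^0$ and the $H^1$ of $f^*T_V(-\log D)(-\Sigma)$.
\end{parn}

\begin{parn}\label{par:free}
A \emph{partial completion} of $X$ is a smooth quasi-projective variety $V\supset X$ such that $E=V\setminus X$ is a smooth irreducible divisor. Let $\Hom_m(V)$ be the scheme of morphisms $\gamma:\PP^1\to V$ with $\gamma^*E=m\cdot\infty$. We call $m\geq1$ the \emph{contact order}, and we put
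\[
\cT=\cT_\gamma=\gamma^*T_V(-\log E).
\]
We say that $\gamma$ is \emph{free} if $\cT$ is globally generated. In that case, let $\cT^+\subset\cT$ be the sum of the summands of positive degree. It is the common kernel of the forms $\lambda\in H^0(\cT^\vee)$. For $\tau_1\neq\tau_2$ in $\A^1$, the image of $H^0(\cT)$ in $\cT_{\tau_1}\oplus\cT_{\tau_2}$ is
\begin{equation}\label{eq:two}
\{(v_1,v_2)\ :\ \lambda(v_1)=\lambda(v_2)\ \text{ for all }\lambda\in H^0(\cT^\vee)\},
\end{equation}
which has dimension $n+\rk\cT^+$. At any point of $\PP^1$, the derivatives of the sections of $\cT$ vanishing at that point form the fiber of $\cT^+$.

By \ref{par:def}, free curves form a smooth open subscheme of $\Hom_m(V)$, on which the evaluations $(\gamma,\tau)\mapsto\gamma(\tau)\in X$ and $\gamma\mapsto\gamma(\infty)\in E$ are smooth. Its components are covering families, so \eqref{eq:two} gives $\rk\cT^+\leq r(X)$ for every free curve.
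\end{parn}

\begin{lem}\label{lem:free}
Let $M$ be a covering family, and let $m$ be the ramification index over $K$ of the valuation $\operatorname{ord}_\infty$ of $\C(M)(\tau)$. There is a partial completion $V$ such that a general member of $M$ extends to a free curve in $\Hom_m(V)$ with $\rk\cT^+\geq r(M)$.
\end{lem}
\begin{proof}
The restriction $v$ of $\operatorname{ord}_\infty$ to $K$ is negative on some coordinate function. So it is nontrivial and has no center on $X$. By Abhyankar's inequality its residue field has transcendence degree $n-1$. Starting from a projective completion and blowing up the center of $v$ repeatedly, we make this center a divisor $E$, at whose generic point the model is smooth \cite[Lemma 2.45]{KoM98}. Removing a closed subset of the boundary gives a partial completion $V=X\cup E$. The map $M\times\PP^1\dashrightarrow V$ sends the generic point of $M\times\{\infty\}$ to that of $E$, with ramification index $m$. After shrinking $M$, we get a morphism $M\to\Hom_m(V)$.

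By generic smoothness applied to $e$, the bundle $\cT$ of a general member is generically generated by global sections, hence globally generated. The vector field $\partial_\tau$ maps into $\cT^+$, so the image of the differential of $e_2$ lies in \eqref{eq:two}. Thus $\rk\cT^+\geq r(M)$.
\end{proof}

\subsection{Existence of covering families}

The next statement is a consequence of \cite{BCHM,BDPP,CT26}, and we do not claim it as new. The affine case has a short proof by Mori's method and a rescaling argument, which we include for completeness.

\begin{prop}\label{prop:uniruled}
The variety $X$ has a covering family if and only if $\kappa(X)<0$.
\end{prop}
\begin{proof}
A free curve has $\deg\cT>0$, so every logarithmic pluricanonical form vanishes along it. By Lemma \ref{lem:free}, a covering family thus forces $\kappa(X)<0$.

Conversely, choose an SNC completion $(\overline X,D)$ with a morphism to $\PP^N$ extending $X\subset\A^N$. The pull-back $H$ of the hyperplane at infinity is big and base point free, with support $D$. For a general $H'\in|H|$ and a small rational $\epsilon>0$, the divisor $D-\epsilon H+\epsilon H'\sim_{\mathbb Q}D$ is a big klt boundary. By the non-vanishing theorem \cite[Theorem D]{BCHM}, $\kappa(X)<0$ therefore implies that $K_{\overline X}+D$ is not pseudo-effective. By \cite{BDPP}, a general point of $X$ then lies in the image of a morphism $f:C\to\overline X$, from a smooth projective curve of some genus $g$, with $a=-\deg f^*(K_{\overline X}+D)>0$. Put $h=\deg f^*H$ and fix an integer $d>nh/a$.

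Let $X_d$ be the set of points $\gamma(0)$, for $\gamma\in H_d$ nonconstant. It is the image of a scheme projective over $X$, namely the quotient of the nonconstant part of $H_d$ by rescaling of $\tau$. So $X_d$ is closed, and the inclusion $f(C)\cap X\subset X_d$ may be checked after reduction to algebraically closed fields $k$ of positive characteristic.

Suppose that it fails for some $k$. Then only finitely many points of $C$ map to $X_d$. Compose $f$ with a Frobenius morphism of large degree $q$, keeping the notation $f:C\to\overline X$. Let $b$ be the largest integer with $qa+n(1-g)-nb>0$, and let $\Sigma\subset C$ consist of $b$ points mapping to $X\setminus X_d$. By \ref{par:def}, $f$ moves in a nonconstant family over an affine curve, with $f^*H$ and $f|_\Sigma$ fixed. The coordinates of its members lie in the fixed vector space $H^0(C,f^*H)$, so they have a pole at some place of the parameter curve. We obtain a solution
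\[
F\in H^0(C,f^*H)^N\otimes k((t))
\]
of the equations of $X$, and an integer $\mu>0$, such that $t^\mu F$ has a nonzero reduction modulo $t$. This reduction vanishes on $\Sigma$, so at some point of $\Sigma$ it has order $d_0$ with $1\leq d_0\leq qh/b$.

In a local parameter $z$ at that point, write $F=x+\sum_{i\geq1}a_iz^i$. We have $\operatorname{ord}_ta_i\geq-\mu$, with equality for $i=d_0$. Hence $\theta=\max_i(-\operatorname{ord}_t(a_i)/i)$ is attained, and only for indices $i\leq d_0$. The substitution $z=t^\theta\tau$ gives an integral series whose reduction is an $\A^1$-curve of degree at most $d_0$ with value $x$ at $0$. For large $q$ we have $qh/b<d$, which contradicts $x\notin X_d$.

So the closed sets $X_d$ cover a dense open subset of $X$. Since $\C$ is uncountable, one of them is $X$, and some component of the corresponding $H_d$ is a covering family.
\end{proof}

\section{The maximal $\A^1$-connected fibration}

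In this section $\kappa(X)<0$ and $r=r(X)$. By Lemma \ref{lem:free} and \ref{par:free}, there is a partial completion $V=X\cup E$ and a nonempty irreducible open subscheme $W\subset\Hom_m(V)$ consisting of free curves with $\rk\cT^+=r$. We fix $V$ and $W$.

\subsection{Regluing a curve at infinity}

\begin{parn}\label{par:D}
Let $\eta\in X(\overline K)$ be the geometric generic point. Consider the span in $T_X\otimes\overline K$ of the vectors $c'(0)$, where $c\in X(\overline K[u])$ satisfies $c(0)=\eta$. It is stable under $\operatorname{Gal}(\overline K/K)$, so it defines a subbundle $\cD$ of $T_X$ over a dense open subset of $X$.

The general member of any covering family $M$ is generically tangent to $\cD$. Indeed, the $\overline K$-points $(\gamma,\tau_0)$ are dense in the fiber of $M\times\A^1\to X$ over $\eta$, and each of them gives a curve $c(u)=\gamma(\tau_0+u)$ as above.
\end{parn}

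The next proposition says that a single curve of $W$ accounts for the directions of all covering families.

\begin{prop}\label{prop:reglue}
For a general $\gamma\in W$, the bundles $\cT^+$ and $\gamma^*\cD$ coincide at the generic point of $\PP^1$. In particular $\rk\cD=r$.
\end{prop}
\begin{proof}
For a general $\tau_0$, the morphism $\gamma\mapsto(\gamma(\tau_0),\gamma'(\tau_0))$ maps a dense open subset of $W$ to the total space of $\cD$. Its differential has rank $n+r$ by \ref{par:free}. So $\rk\cD\geq r$, and it suffices to prove that $\gamma^*\cD\subset\cT^+$.

\smallskip
\emph{Step 1: local description at infinity.}
Choose a finite extension $L$ of $K$ and curves $c_i\in X(L[u])$ with $c_i(0)=\eta$, such that the $c_i'(0)$ form a basis of $\cD\otimes L$. Let $\widetilde V$ be the normalization of $V$ in $L$, and let $\widetilde E\subset\widetilde V$ be a prime divisor over $E$. A general point $\tilde p\in\widetilde E$ has the following properties. There are formal coordinates $(z,y)=(z_1,\dots,z_{n-1},y)$ at $\tilde p$ and $(z,x)$ at its image $p$, in which $E=\{x=0\}$ and $\widetilde V\to V$ is given by $x=y^b$. Near $\tilde p$ and outside $\widetilde E$, the coefficients of the $c_i$ are regular and the $c_i'(0)$ form a basis of the pull-back of $\cD$.

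Since $W\to E$ is dominant, a general $\gamma\in W$ sends $\infty$ to such a point $p$. Replace $\gamma(\tau)$ by $\gamma(\tau^b)$. This replaces $\cT$ and $\cT^+$ by their pull-backs, so $\gamma$ is still free with $\rk\cT^+=r$. Put $s=1/\tau$. The germ of $\gamma$ at infinity now lifts to an arc $(z^{(0)}(s),y^{(0)}(s))$ centered at $\tilde p$, with $y^{(0)}\neq0$.

Fix one of the $c_i$ and expand it at $\tilde p$. We get a point
\[
\Phi(z,y,u)\in X\big(\C[[z,y]][y^{-1}][u]\big)
\]
such that $\Phi(z,y,0)$ is the point with coordinates $(z,y^b)$. Put
\[
\xi=\partial_u\Phi(z^{(0)},y^{(0)},0)\in\cT\otimes\C((s)).
\]
We must show that $\lambda(\xi)=0$ for every $\lambda\in H^0(\cT^\vee)$.

\smallskip
\emph{Step 2: regluing.}
Let $\Lambda=\cT\otimes\C[[s]]$. It has the basis $\partial_{z_1},\dots,\partial_{z_{n-1}},y\partial_y$, because $y\partial_y=b\,x\partial_x$. The vanishing of $H^1(\PP^1,\cT)$ means that
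\begin{equation}\label{eq:split}
\cT\otimes\C((s))=H^0(\A^1,\cT)+\Lambda.
\end{equation}
Let $a\in\C((s))$ be arbitrary, and choose $\delta_0\in H^0(\A^1,\cT)$ with $\delta_0-a\xi\in\Lambda$. Let $\delta_1,\dots,\delta_k$ be a basis of $H^0(\PP^1,\cT)$. Put $R=\C[[\epsilon_0,\dots,\epsilon_k]]$, with maximal ideal $\mathfrak m$, and $R_j=R/\mathfrak m^{j+1}$. We construct compatible liftings
\[
\gamma^{(j)}\in X(R_j[\tau]),\qquad z^{(j)}\in R_j[[s]]^{n-1},\qquad y^{(j)}\in y^{(0)}\cdot R_j[[s]]^\times
\]
of $\gamma$, $z^{(0)}$ and $y^{(0)}$, such that $\gamma^{(1)}=\gamma+\sum_i\epsilon_i\delta_i$ and
\begin{equation}\label{eq:glue}
\gamma^{(j)}=\Phi\big(z^{(j)},y^{(j)},\epsilon_0a\big)\quad\text{in }X\big(R_j((s))\big).
\end{equation}
The right hand side makes sense because $z^{(j)}$ and $y^{(j)}$ have entries in the maximal ideal of $R_j[[s]]$, and $y^{(j)}$ is invertible in $R_j((s))$.

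For $j=1$, the elements $\delta_0-a\xi,\delta_1,\dots,\delta_k$ of $\Lambda$ give the required first order variations of $z$ and $\log y$. Given a solution for some $j\geq1$, lift $\gamma^{(j)}$ to $R_{j+1}[\tau]$ using the smoothness of $X$, and lift $z^{(j)}$ and the unit $y^{(j)}/y^{(0)}$ arbitrarily. The two sides of \eqref{eq:glue} then differ by an element of $\cT\otimes\C((s))\otimes I$, where $I=\mathfrak m^{j+1}/\mathfrak m^{j+2}$. Changing the first lift modifies this difference by an arbitrary element of $H^0(\A^1,\cT)\otimes I$. Changing the other two modifies it by an arbitrary element of $\Lambda\otimes I$. By \eqref{eq:split} we can make it zero.

\smallskip
\emph{Step 3: algebraization.}
The coordinates of $\Phi$ are polynomials in $u$ and $y^{-1}$ with coefficients in $\C[[z,y]]$. So the pole order in $s$ of the right hand side of \eqref{eq:glue} is bounded by an integer $d$ independent of $j$. The $\gamma^{(j)}$ therefore define a morphism $\operatorname{Spec}R\to H_d$. As $R$ is a domain, it factors through a reduced irreducible component $M$ of $H_d$.

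Fix $\tau_1\neq\tau_2$ in $\A^1$. Evaluation at these points gives a morphism $\operatorname{Spec}R\to X\times X$, whose differential at the closed point has image spanned by the vectors
\[
(\delta_i(\tau_1),\delta_i(\tau_2)),\qquad0\leq i\leq k.
\]
Elements of $R$ with independent linear parts are algebraically independent. It follows that $M$ is a covering family, and that this span has dimension at most $n+r(M)\leq n+r$. But the vectors with $i\geq1$ already span the space \eqref{eq:two}, of dimension $n+r$. Hence $(\delta_0(\tau_1),\delta_0(\tau_2))$ belongs to \eqref{eq:two}.

This holds for all $\tau_1\neq\tau_2$, so the polynomial $\lambda(\delta_0)$ is constant for each $\lambda\in H^0(\cT^\vee)$. Therefore
\[
a\,\lambda(\xi)=\lambda(\delta_0)-\lambda(\delta_0-a\xi)\in\C[[s]].
\]
Since $a\in\C((s))$ was arbitrary, $\lambda(\xi)=0$.
\end{proof}

\subsection{Construction of the fibration}

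\begin{thm}\label{thm:quotient}
There is a dense affine open subset $X^\circ\subset X$ and a smooth morphism $\varphi:X^\circ\to B$ onto a smooth affine variety, with connected fibers of dimension $r$, such that:

a) Two general points of a general fiber of $\varphi$ lie on an $\A^1$-curve contained in that fiber.

b) The rational map $\varphi$ is constant on the general member of every covering family of $X$.
\end{thm}
\begin{proof}
Let $\Gamma\subset X\times X$ be the closure of the image of the two-point evaluation of $W$. It is irreducible of dimension $n+r$, and its tangent space at a general point $(\gamma(\tau_1),\gamma(\tau_2))$ is \eqref{eq:two}. The fiber of the first projection through that point thus has tangent space $0\oplus\cT^+_{\tau_2}$, which equals $0\oplus\cD_{\gamma(\tau_2)}$ by Proposition \ref{prop:reglue}. So a general point of $X$ lies on an $r$-dimensional algebraic subvariety tangent to $\cD$. In other words, $\cD$ is a foliation with algebraic leaves. It is then the relative tangent sheaf of a dominant rational map $\varphi:X\dashrightarrow B$ with irreducible general fibers (see \cite[Lemma 3.2]{AD13}). Assertion b) follows from \ref{par:D}.

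We may assume that $B$ is smooth and closed in an affine space, so that $\varphi$ is given by rational functions $\varphi_1,\dots,\varphi_l$. Let $X^\circ$ be the complement of their polar divisors. It is affine because $X$ is smooth and affine. After shrinking $B$, the morphism $\varphi:X^\circ\to B$ is smooth and surjective, with connected fibers.

The maps $\varphi_i:X\dashrightarrow\PP^1$ are defined outside a closed subset of codimension at least two. Since $W\times\A^1\to X$ is smooth, the affine part of a general $\gamma\in W$ avoids this subset. Each $\varphi_i\circ\gamma:\A^1\to\PP^1$ is constant by b), and its value is finite because $\gamma$ meets $X^\circ$. Hence $\gamma(\A^1)$ is entirely contained in a fiber of $X^\circ\to B$. Finally, $\Gamma$ is contained in the closure of the irreducible variety $X^\circ\times_BX^\circ$ and has the same dimension. This proves a).
\end{proof}

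\section{Existence of cylinders}

\subsection{Modifications at infinity}

Let $\gamma\in\Hom_m(V)$ be free. By \emph{coordinates at infinity} we mean a regular system of parameters $z_1,\dots,z_{n-1},x$ of the local ring of $V$ at $p=\gamma(\infty)$, with $E=\{x=0\}$. The forms $dz_i$ are linear forms on the fiber $\cT_\infty$, and their common kernel is the line spanned by $x\partial_x$.

\begin{lem}\label{lem:modify}
Suppose that $\gamma^*z_1$ has a simple zero at $\infty$, and that $dz_1$ does not vanish identically on $\cT^+_\infty$. Then there is a partial completion $V'$ of $X$ in which $\gamma|_{\A^1}$ extends to a free curve of contact order $1$, whose bundle $\cT'$ has degree $\deg\cT-1$.
\end{lem}
\begin{proof}
After removing from $V$ a closed subset of $E\setminus\{p\}$, we may assume that the coordinates define an \'etale map on a neighbourhood of $E$, in which $E=\{x=0\}$. Blow up the closed subscheme $\{x=z_1^m=0\}$ of $E$. The blow-up has a smooth chart with coordinates $z_1,\dots,z_{n-1}$ and $w=x/z_1^m$. Let $V'$ be the union of $X$ and of the open subset $\{w\neq0\}$ of this chart. Its boundary is the smooth divisor $E'=\{z_1=0\}$ of that open subset. Since $\gamma^*w$ is a unit at $\infty$, the curve extends to $V'$ with contact order $1$. We discard the components of $E'$ which it does not meet.

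The forms $dz_1/z_1,dz_2,\dots,dz_{n-1},dx/x$ are a basis of $\Omega^1_{V'}(\log E')$ along $E'$. Hence there is an exact sequence
\[
0\to\cT'\to\cT\xrightarrow{dz_1}\C_\infty\to0.
\]
By hypothesis, $H^0(\cT(-1))\to\C_\infty$ is onto. So $H^1(\cT'(-1))=0$, and $\cT'$ is globally generated.
\end{proof}

\subsection{Smooth affine lines}

\begin{prop}\label{prop:embedded}
If $\kappa(X)<0$, then some partial completion of $X$ carries a free curve of contact order $1$ whose restriction to $\A^1$ is a closed embedding.
\end{prop}
\begin{proof}
We keep the notation of Section 2.

\smallskip
\emph{Case $r\geq3$.}
Consider the closed subscheme of $W\times\{(\tau_1,\tau_2):\tau_1\neq\tau_2\}$ defined by $\gamma(\tau_1)=\gamma(\tau_2)$. By \eqref{eq:two}, the differences $\delta(\tau_1)-\delta(\tau_2)$, for $\delta\in H^0(\cT)$, span a space of dimension at least $r$ at each of its points. So it has codimension at least $3$, and it does not dominate $W$. In the same way, the sections vanishing at $\tau$ show that the locus $\gamma'(\tau)=0$ has codimension at least $r$ in $W\times\A^1$. A general $\gamma\in W$ is therefore injective and unramified on $\A^1$. Being finite, it is a closed embedding.

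It remains to lower the contact order. Take coordinates at infinity for one such curve, and consider on a neighbourhood of it in $W$ the function
\[
\gamma\longmapsto\frac{d(z\circ\gamma)}{ds}\Big|_{s=0}\in\C^{n-1},\qquad s=1/\tau.
\]
Let $\delta\in H^0(\cT)$ vanish at $\infty$, with derivative $v\in\cT^+_\infty$. The derivative of this function in the direction $\delta$ is $dz(v)$, which is nonzero for some $v$ since $r\geq2$. So the function is nonzero at a general $\gamma$. Center the coordinates at the new point $\gamma(\infty)$, and replace $z_1$ by a general linear combination of the $z_i$. Both hypotheses of Lemma \ref{lem:modify} then hold, and the lemma gives the required curve.

\smallskip
\emph{Case $r\leq2$.}
By Theorem \ref{thm:quotient} and Proposition \ref{prop:uniruled}, the general fibers of $\varphi:X^\circ\to B$ are smooth affine curves or surfaces of negative Kodaira dimension. If $r=1$ they are affine lines, and so is the generic fiber. If $r=2$ they contain cylinders by \cite{MS80}. The main theorem of \cite{DK16} states that a family of smooth affine surfaces containing cylinders factors through an $\A^1$-fibration, after a finite \'etale extension of a dense open subset of its base. In both cases, after shrinking $B$, we obtain a connected finite \'etale cover $T\to B$, a variety $Z$ over $T$, and an open embedding of $T$-schemes
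\[
Z\times\A^1\hookrightarrow X^\circ\times_BT.
\]
Projecting to $X$, we view $Z$ as a covering family. Each member is embedded in a fiber of $\varphi$, and is finite over $X$. So it is a closed embedding into $X$.

The valuation $\operatorname{ord}_\infty$ of $\C(Z)(\tau)=K\otimes_{\C(B)}\C(T)$ is trivial on $\C(T)$. The valuation ring $\cO_v$ of its restriction to $K$ thus contains $\C(B)$, and $\cO_v\otimes_{\C(B)}\C(T)$ is finite \'etale over $\cO_v$. So the ramification index is $1$, and Lemma \ref{lem:free} concludes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof that a) implies b)]
Among all partial completions $V$ and curves $\gamma$ as in Proposition \ref{prop:embedded}, choose a pair for which $\deg\cT$ is minimal.

Suppose that $\rk\cT^+\geq2$. We can choose coordinates at infinity so that $dz_1$ is nonzero on $\cT^+_\infty$. Adding a multiple of $x$ to $z_1$ does not change $dz_1$ on $\cT_\infty$. Since the contact order is $1$, we can thereby arrange that $\gamma^*z_1$ has a simple zero. Lemma \ref{lem:modify} then contradicts minimality. So $\rk\cT^+\leq1$.

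The morphism $\gamma$ embeds $\PP^1$ as a curve $C\subset V$ which meets $E$ transversally in one point. We thus have an exact sequence of vector bundles
\[
0\to T_{\PP^1}(-\infty)\simeq\cO(1)\to\cT\to N_{C/V}\to0.
\]
The subbundle $\cO(1)$ lies in $\cT^+$, hence equals it. So $N_{C/V}\simeq\cT/\cT^+$ is trivial. By resolution of singularities, $V$ embeds in a smooth projective variety in which the complement of $X$ is an SNC divisor. This gives b).
\end{proof}

\begin{proof}[Proof that b) implies c)]
Put $N=N_{C/\overline X}$. Since $H^1(N)=0$, the Hilbert scheme of $\overline X$ is smooth of dimension $n-1$ at $[C]$. Let $Z$ be a smooth irreducible affine neighbourhood of $[C]$ parametrizing smooth rational curves not contained in $D$. Let $\mathcal C\to Z$ be the universal curve, with evaluation $\overline\pi:\mathcal C\to\overline X$.

As $H^0(N)\otimes\cO_C\to N$ is an isomorphism, $\overline\pi$ is \'etale along $C$. Since $\mathcal C\to Z$ is proper, we may shrink $Z$ so that $\overline\pi$ is \'etale everywhere. The relative Cartier divisor $\overline\pi^*D$ has degree one, so it is a section of $\mathcal C\to Z$. After a further shrinking, its complement is $Z\times\A^1$. Let $\pi$ be the restriction of $\overline\pi$ to it.

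For each $z\in Z$, the local homeomorphism $\overline\pi$ is injective on the compact set $\mathcal C_z$. It is therefore injective on a neighbourhood of $\mathcal C_z$. By properness, this neighbourhood contains the preimage of a neighbourhood $U$ of $z$.
\end{proof}

\begin{proof}[End of the proof]
Condition c) implies d), by taking for $U$ a small ball. If d) holds, the curves in question are smooth algebraic curves biholomorphic to $\C$, hence isomorphic to $\A^1$. The Zariski closed sets $X_d$ from the proof of Proposition \ref{prop:uniruled} then cover a nonempty Euclidean open subset of $X$. By Baire's theorem one of them is $X$. So $X$ has a covering family, and $\kappa(X)<0$.
\end{proof}

\subsection{Families and examples}

The following is the counterpart of the main theorem of \cite{DK16} in arbitrary relative dimension.

\begin{cor}
Let $f:X\to S$ be a dominant affine morphism of complex varieties whose general fibers are smooth and connected, of negative Kodaira dimension. Then there exist a dense open subset $S_*\subset S$, a finite \'etale cover $T\to S_*$, a smooth $T$-variety $Z$, and an \'etale $T$-morphism $Z\times\A^1\to X\times_ST$ which embeds every line $\{z\}\times\A^1$ as a closed curve.
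\end{cor}
\begin{proof}
The geometric generic fiber of $f$ is smooth, affine and connected. It has negative Kodaira dimension by the Lefschetz principle argument of \cite[\S2.1]{DK16}, which does not depend on the dimension of the fibers. The algebraic closure of $\C(S)$ is isomorphic to $\C$ as a field. By the main theorem, this fiber therefore receives an \'etale morphism from a cylinder which is a closed embedding on each line. These data are defined over a finite extension of $\C(S)$. They spread out over the normalization $T$, in that extension, of a sufficiently small open subset $S_*$ of $S$.
\end{proof}

\begin{example}
Let $F(x_0,\dots,x_3)$ be a cubic form defining a smooth surface, and let $X=\{F=1\}\subset\A^4$. Then $\kappa(X)<0$, so $X$ contains an analytic cylinder $U\times\A^1$. On the other hand $X$ contains no Zariski cylinder \cite{DK15}, and it is simply connected, being the Milnor fiber of an isolated threefold singularity. So in condition c) one cannot ask that $Z\times\A^1$ be open in $X$, or even in a finite \'etale cover of $X$.
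\end{example}

\begin{example}
The affineness of $X$ cannot be weakened to quasi-affineness. Let $G\subset\mathrm{SL}_2(\C)$ be a finite non-cyclic subgroup, and let $X=(\A^2\setminus\{0\})/G$. This smooth surface is covered by images of lines, so $\kappa(X)<0$. If it satisfied b), it would contain a Zariski cylinder. This is impossible, because a normal affine surface containing a cylinder has only cyclic quotient singularities \cite{Mi81}, whereas $\A^2/G$ has a non-cyclic one.
\end{example}

\end{document}
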